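\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\T{{\mathbf{T}}}
\newcommand\I{{\mathrm{I}}}
\newcommand\II{{\mathrm{II}}}
\newcommand\app{{\mathrm{app}}}
\newcommand\W{{\mathcal{W}}}
\renewcommand\Re{\operatorname{Re}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{question}[subsection]{Question}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[Enstrophy growth beyond the Kolmogorov scaling]{Enstrophy growth beyond the Kolmogorov scaling for the periodic Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How large can the $H^1$ norm of a smooth solution of the unforced periodic Navier-Stokes system
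\begin{align*}
\partial_t u + (u \cdot \nabla) u &= \Delta u - \nabla p \\
\nabla \cdot u &= 0
\end{align*}
become in three dimensions, if initially it is at most $A$? Kolmogorov's dissipation law, the Burgers equation and numerical optimisation all suggest the answer $A^{3/2}$. We construct smooth solutions which reach $A^{13/8-o(1)}$, and whose speed never exceeds $A$. In physical terms, the energy dissipation rate of a bounded, freely evolving flow can exceed the Kolmogorov rate by the power $1/4-o(1)$ of the Reynolds number. In particular the \emph{a priori} bound in Tao's quantitative formulation of the regularity problem, if it exists, grows at least like $A^{13/8-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^3 := (\R/2\pi\Z)^3$. We study smooth solutions $u: [0,T]\times\T^3 \to \R^3$, $p: [0,T]\times\T^3\to\R$ of the unforced Navier-Stokes system
\begin{equation}\label{ns}
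\begin{split}
\partial_t u + (u \cdot \nabla) u &= \nu \Delta u - \nabla p \\
\nabla \cdot u &= 0 \\
u(0,x) &= u_0(x),
\end{split}
\end{equation}
with $\nu=1$ unless another value is specified. For $A \geq 1$, let $F(A)$ be the supremum of $\|u(T)\|_{H^1}$ over all $T$ and all such solutions with $\|u_0\|_{H^1}\leq A$. Tao \cite{tao} proved that global regularity for \eqref{ns} holds exactly when $F$ is everywhere finite. He asked how fast $F$ grows, and noted that even a lower bound $A^{1+\eta}$ looked difficult\footnote{The torus in \cite{tao} has period $1$, which changes only constants.}.

There is a natural guess. The energy identity gives $\int \|\nabla u\|_{L^2}^2\,dt \leq A^2$, and a flow of speed $A$ turns over in time $1/A$. So the root mean square of $\|\nabla u\|_{L^2}$ over a turnover time is at most $A^{3/2}$, and Kolmogorov's dissipation law \cite{frisch} says that turbulent flows attain this order. The exponent $3/2$ is the correct one for the Burgers equation \cite{ap}, \cite{pel}, \cite{adn}. For \eqref{ns}, Kang, Yun and Protas \cite{kyp} maximised the enstrophy $\mathcal E = \frac12\|\nabla u\|_{L^2}^2$ numerically, continuing a programme begun in \cite{ld}, and found the same law $\max \mathcal E \sim \mathcal E_0^{3/2}$; see \cite{protas} for a survey.

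Singularities are one possible obstruction to this law. Blowup with a smooth external force was announced in \cite{openai}. Chen and Xie \cite{cx} report that Alp\"oge and Buckmaster have also announced unforced blowup on $\R^3$, resting on a computer-assisted verification. We have not seen that work and do not use it; if it is confirmed and carries over to the torus, then $F(A)=\infty$ for large $A$. A singular solution has unbounded velocity, however, whereas Kolmogorov's law compares the dissipation with the actual speed of the fluid. We therefore also consider the quantity $F_\flat(A) \leq F(A)$, defined by the same supremum taken over those solutions for which $|u| \leq A$ on $[0,T]\times\T^3$. It is finite whether or not singularities exist, with $F_\flat(A)\lesssim A^2$ (Proposition \ref{upper}).

\begin{question}[The three-halves law]\label{q}
Is $F(A)\lesssim A^{3/2}$? Is at least $F_\flat(A) \lesssim A^{3/2}$?
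\end{question}

Our main result shows that both bounds fail by a power of $A$.

\begin{theorem}[Growth beyond the Kolmogorov scaling]\label{main}
Let $\eta>0$. For all sufficiently large $A$ there are a time $0<T\leq 1$ and a smooth mean zero solution of \eqref{ns} on $[0,T]$ such that
$$ \|u_0\|_{H^1}\leq A, \qquad \sup_{[0,T]\times\T^3}|u| \leq A, \qquad \|u(T)\|_{H^1}\geq A^{13/8-\eta}. $$
In particular $F(A)\geq F_\flat(A)\geq A^{13/8-\eta}$.
\end{theorem}

Taking $A = 1/\nu$ and rescaling, we obtain

\begin{corollary}[Unbounded dissipation rate]
Let $\eta>0$. For all sufficiently small $\nu$ there is a smooth solution of \eqref{ns} with viscosity $\nu$, on some interval $[0,T]$, with $\|u_0\|_{H^1}\leq 1$, $|u|\leq 1$ and
$$ \nu\|\nabla u(T)\|_{L^2}^2 \geq \nu^{-1/4+\eta}. $$
\end{corollary}

Theorem \ref{main} does not decide whether $F$ is finite, and it leaves a gap between $13/8$ and $2$ for $F_\flat$. We know of no earlier lower bound for $F_\flat$ beyond the exponent $3/2$. Constructions of enhanced or anomalous dissipation such as \cite{jy}, \cite{bdl} (the latter with a force) use flows independent of one coordinate, and Proposition \ref{upper} shows that bounded unforced flows of that type obey the three-halves law. The norm growth found in \cite{palasek} and \cite{cx} concerns $BMO^{-1}$ and $L^p$, $2<p<3$, respectively.

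Here is the mechanism, for viscosity $\nu\approx m^{-2}$ and speed about $1$, ignoring small powers of $m$. Up to an exponentially small error the flow is axisymmetric with swirl.
\begin{itemize}
\item[(a)] A centrifugal instability amplifies a stack of radial jets of thickness $1/m$, from amplitude $1/m$ to amplitude $1$. The swirl becomes layered in the same way. Now $\|\nabla u\|_{L^2}^2\approx m^2 \approx 1/\nu$, which is the Kolmogorov level.
\item[(b)] The jets form a shear flow with shear rate $m$. We design it to be weakly unstable, and plant an exponentially small wave on it. The wave becomes visible only in a final time interval of length $1/m$, and does so everywhere at once.
\item[(c)] The saddle points created by the wave compress the swirl into $m$ sheets of the viscous thickness $(\nu/m)^{1/2}=m^{-3/2}$. This gives $\|\nabla u\|_{L^2}^2\approx m^{5/2}$.
\end{itemize}
The difficulty is that (c) is a strongly nonlinear effect, and it must be produced by a wave that we can still control. If the wave has relative growth rate $\gamma\ll1$ and amplitude $B$, its saddles compress by a factor $\exp(c\sqrt B/\gamma)$. We place the saddles where the vorticity is constant, so that the compression does not act back on the wave, which then stays almost linear for $B\ll\gamma$. The proof takes place in the window $\gamma^2\ll B\ll\gamma$.

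Several ingredients are classical. The first instability is Rayleigh's \cite{rayleigh}, in the short wave form of \cite{lh}; secondary instabilities of such layers are familiar from G\"ortler vortices \cite{hh}. The amplification of short waves by a background flow also drives the blowup constructions \cite{cmz}, \cite{openai}. Our weak instability is a resonance of two waves of opposite pseudomomentum, as in \cite{cairns}, and our weighted enstrophy is of Rayleigh-Arnold type \cite{arnold}. The passage from a high order approximate solution to a true one follows Grenier \cite{grenier}. Saddle points have been used to produce large gradients in \cite{denisov}, \cite{zlatos}.

\subsection{Notation}

We fix a large absolute integer $M$, then $0<\delta<1/(1000M)$, and let the integer $m$ tend to infinity. Put
$$ \eps := m^{-\delta},\qquad \rho := \eps^M,\qquad a := \rho^{20},\qquad N := \lceil am\rceil .$$
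We write $f\lesssim g$ or $f=O(g)$ for $|f|\leq Cg$, where $C$ may depend on $M$, $\delta$ and the number of derivatives involved, but not on $m$. The letter $\ell$ stands for $(\log m)^C$ with such a $C$. The letter $K$ stands for $\eps^{-C}$ with $C$ \emph{absolute}. Both may change from line to line. Only finitely many values of $K$ occur, so by taking $M$ large we may assume that always $K\leq\rho^{-1/100}$.

We fix a cutoff $\chi:\R\to[0,1]$ which equals $1$ on $[-\frac12,\frac12]$, is supported in $[-1,1]$, and is the square of a nonnegative Gevrey function of order $1+\delta$.

\section{Review of upper bounds and of axisymmetric flows}

We begin with the two upper bounds quoted above.

\begin{proposition}[Upper bounds]\label{upper}
Let $u$ be a smooth solution of \eqref{ns} with $\|u_0\|_{H^1}\leq A$ and $|u|\leq A$. Then $\|u(t)\|_{H^1}\lesssim A^2$. If $u$ is independent of $x_3$, then $\|u(t)\|_{H^1}\lesssim A^{3/2}$.
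\end{proposition}

\begin{proof}
All unmarked norms here are $L^2$ norms. We have $\|u\|\leq A$, so $\|\nabla u\|^2\leq A\|\Delta u\|$, and
$$ \tfrac12\partial_t\|\nabla u\|^2\leq \|\Delta u\|(A\|\nabla u\|-\|\Delta u\|). $$
The right side is negative when $\|\nabla u\|>A^2$. In the second case $u_h=(u_1,u_2)$ is a planar solution, so $\|\nabla u_h\|\leq A$, and $u_3$ is a passive scalar. Hence
$$ \tfrac12\partial_t\|\nabla u_3\|^2+\|\Delta u_3\|^2\lesssim A\|\nabla u_3\|_{L^4}^2\lesssim A^2\|\Delta u_3\|. $$
As $\|\nabla u_3\|^2\leq A\|\Delta u_3\|$, the norm $\|\nabla u_3\|$ decreases when it exceeds a large multiple of $A^{3/2}$.
\end{proof}

From now on we use the viscosity $\nu:=\rho m^{-2}$. In cylindrical coordinates $(r,\phi,z)$ put $y:=(r^2-1)/2$ and $R:=r^2=1+2y$. For the axisymmetric field
\begin{equation}\label{field}
v = r^{-1}\psi_z\, e_r + r^{-1}\Gamma\, e_\phi - \psi_y\, e_z,
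\end{equation}
whose azimuthal vorticity we call $r\zeta$, the system \eqref{ns} reads
\begin{equation}\label{axi}
\begin{split}
\partial_t\zeta+\psi_z\zeta_y-\psi_y\zeta_z &= R^{-2}\partial_z(\Gamma^2)+\nu(\zeta_{zz}+R\zeta_{yy}+2R'\zeta_y)\\
\partial_t\Gamma+\psi_z\Gamma_y-\psi_y\Gamma_z &= \nu(\Gamma_{zz}+R\Gamma_{yy})\\
\zeta &= R^{-1}\psi_{zz}+\psi_{yy}.
\end{split}
\end{equation}
Our solution will be concentrated in $|y|\leq2\rho$. We therefore \emph{redefine} $R:=1+2y\chi(y/20\rho)$, which changes nothing for $|y|\leq10\rho$, and pose \eqref{axi} for $y\in\R$. All functions have period $2\pi/m$ in $z$, with $\zeta,\psi$ odd and $\Gamma$ even. This is a planar Boussinesq system with full diffusion. The maximum principle for $\Gamma$ and the $L^2$ estimate for $\zeta$ give global smooth solutions for smooth compactly supported $(\zeta,\Gamma)(0)$.

The background swirl is
$$ \Gamma_0(y):=\chi(y/2\rho)\sqrt{1-R^2/4},\qquad\text{so that}\quad 2\Gamma_0\Gamma_0'=-R\quad\text{for }|y|\leq\rho. $$
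We work on $0\leq t\leq T_*:=\log(\rho^{40}m)$, and introduce
\begin{gather*}
\alpha:=ae^{t-T_*},\qquad h:=\frac1{m\alpha},\qquad s:=m(\alpha-a),\qquad X:=my,\qquad Z:=mz,\\
\psi=m^{-1}\alpha\Psi,\qquad\zeta=m\alpha\,\omega,\qquad\Gamma=\Gamma_0+\alpha\vartheta.
\end{gather*}
The fast time $s$ ranges over an interval $[s_*,0]$ with $am/2\leq|s_*|\leq am$. Also $\partial_s=h\partial_t$ and $1/(am)\leq h\leq\rho^{20}$. Writing $\{f,g\}:=f_Zg_X-f_Xg_Z$, we turn \eqref{axi} into
\begin{equation}\label{fast}
\begin{split}
\partial_s\omega+\{\Psi,\omega\} &= h\big[-\omega+R^{-2}\partial_Z(2\Gamma_0\vartheta+\alpha\vartheta^2)\\
&\qquad\qquad+\rho(\omega_{ZZ}+R\omega_{XX}+2R_X\omega_X)\big]\\
\partial_s\vartheta+\{\Psi,\vartheta\} &= h\big[-\vartheta-\Gamma_0'\Psi_Z+\rho(\vartheta_{ZZ}+R\vartheta_{XX})+\nu\alpha^{-1}R\Gamma_0''\big]\\
\omega &= R^{-1}\Psi_{ZZ}+\Psi_{XX},
\end{split}
\end{equation}
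where primes on $\Gamma_0$ are $y$ derivatives. By parity we may restrict to the channel $0\leq Z\leq\pi$, on whose walls $\omega=\Psi=\vartheta_Z=0$. To leading order, \eqref{fast} is the planar Euler equation together with a passive scalar.

\section{A weakly unstable shear flow}

Let $b(x)$ be the multiple of $\exp(-(1-x^2)^{-1/\delta})1_{|x|<1}$ with integral $1$; it is Gevrey of order $1+\delta$. Write $b_{Z_0,w}(Z):=w^{-1}b((Z-Z_0)/w)$. Let $\theta>0$ be a small absolute constant, let $S\in[2,3]$, and put
$$ W_1:=b_{\eps,\theta\eps},\qquad W_2:=(1+S)\,b_{\pi/2,\theta},\qquad W_3:=S\,b_{\pi-2\theta\eps,\theta\eps}. $$
The supports $I_1,I_2,I_3$ of these functions will be called the \emph{layers}. Let $U(Z)$ be the smooth, even, $2\pi$-periodic function of mean zero with
$$ U''=W_1-W_2+W_3\quad\text{on }[0,\pi]. $$
Thus $U'=0$ next to both walls, $U'=1$ between $I_1$ and $I_2$, and $U'=-S$ between $I_2$ and $I_3$. Put $W:=|U''|$ and $W_*:=W+\eps^4$. Let $\varsigma:=-1$ on $[1,2]$ and $\varsigma:=1$ elsewhere, so that $U''=\varsigma W$. We use the norm
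$$ \|f\|_*^2:=\int|f|^2/W_*. $$

The Dirichlet inverse $G_k$ of $k^2-\partial_Z^2$ on $[0,\pi]$ has the kernel
$$ G_k(Z,Z')=\frac{\sinh(kZ)\sinh(k(\pi-Z'))}{k\sinh(k\pi)},\qquad Z\leq Z'. $$
Since $\int W_*\lesssim1$, we have, uniformly in $k\in\R$,
\begin{equation}\label{green}
\|kG_kf\|_{L^\infty}+\|\partial_ZG_kf\|_{L^\infty}\lesssim\|f\|_{L^1}\lesssim\|f\|_*.
\end{equation}
We write $G$ for the Dirichlet inverse of $-\partial_X^2-\partial_Z^2$. The Euler equation linearised at $U$ acts on vorticities $e^{ikX}f(Z)$ by
$$ L_kf:=-ik(Uf+U''G_kf). $$

\begin{proposition}[Spectral theory]\label{spec}
There are $S\in[2,3]$, $\gamma$ comparable to $\eps$, and $c=U(0)+O(\eps)$ such that the following hold, with $\mu:=0.9\gamma$.
\begin{itemize}
\item[(i)] (Unstable mode) There is a point $Z_c$ between $I_2$ and $I_3$, at distance $\gtrsim1$ from both, with $U(Z_c)=c$. The number $\lambda:=\gamma-ic$ is an eigenvalue of $L_1$, with an eigenfunction $\hat\omega$ supported in the layers such that $\|\hat\omega\|_*\lesssim1$ and $\hat\psi:=-G_1\hat\omega$ satisfies $\hat\psi(Z_c)=-1$.
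\item[(ii)] (Gap) For $\Re\sigma=\mu$, the operator $(\sigma-L_1)^{-1}$ has norm at most $K$ on odd periodic functions in $H^{20}$.
\item[(iii)] (No faster growth) For every $k\in\R$ and every $f$,
$$ |\Re\langle ikG_kf,\varsigma f\rangle_{L^2}|\leq1.15\gamma\|f\|_*^2,\qquad|\Re\langle L_kf,f\rangle_*|\leq1.2\gamma\|f\|_*^2. $$
\end{itemize}
\end{proposition}

\begin{proof}
We have $L_1(\sqrt Wf)=-i\sqrt W\mathcal Af$, where $\mathcal A:=U+\varsigma\sqrt WG_1\sqrt W$ acts on $\bigoplus_jL^2(I_j)$. The diagonal blocks of $\mathcal A$ are self-adjoint. Let $e_j$ be the unit vector in the direction of $\sqrt{W_j}$. Freezing $U$ and the kernel on the layers gives, in operator norm and with absolute constants,
\begin{align*}
\mathcal A_{11}&=U(0)+\eps\,e_1\otimes e_1+O(\theta\eps),\\
\mathcal A_{22}&=U(0)+\tfrac\pi2-\tfrac{1+S}2\tanh(\tfrac\pi2)\,e_2\otimes e_2+O(\theta),\\
\mathcal A_{12}=-\mathcal A_{21}^*&=\beta\,e_1\otimes e_2+O(\theta\eps),\qquad\beta:=\frac{\eps\sqrt{1+S}}{2\cosh(\pi/2)}.
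\end{align*}
The remaining off-diagonal blocks are $O(\theta\eps)$.

The number $\frac\pi2-\frac{1+S}2\tanh\frac\pi2$ is positive at $S=2$ and negative at $S=3$. By continuity we can choose $S$ so that the lowest eigenvalue of $\mathcal A_{22}$ is exactly $c_0:=U(0)+\eps$. This eigenvalue is simple, with unit eigenvector $e_2'=e_2+O(\theta)$. Then $\mathcal A$ is within $O(\theta\eps)$ of
$$ \big((U(0)+\eps\,e_1\otimes e_1)\oplus\mathcal A_{22}\oplus\mathcal A_{33}\big)+\beta(e_1\otimes e_2'-e_2'\otimes e_1). $$
The two summands commute, so this operator is normal. Its spectrum is real except for two simple eigenvalues $c_0\pm i\beta$. For small $\theta$, it follows that $\mathcal A$ has an eigenvalue $c+i\gamma=c_0+i\beta+O(\theta\eps)$, with an eigenvector $e_1+ie_2+O(\theta)$ or $e_1-ie_2+O(\theta)$. It also follows that the resolvent of $\mathcal A$ is $O(1/\eps)$ on the line with imaginary part $0.9\gamma$.

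The equation $U(Z_c)=c$ has the root $Z_c=\frac\pi2(1+1/S)+O(\theta)$. Let $\hat\omega$ be $\sqrt W$ times the eigenvector. The layer $I_2$ contributes an amount comparable to $1$ to $|G_1\hat\omega(Z_c)|$, and the other layers contribute $O(\eps)$. After normalising we obtain (i).

To solve $(\sigma-L_1)\omega=g$, write $\omega=(\sigma+iU)^{-1}g+\sqrt Wf$. Then $(\sigma+i\mathcal A)f=-i\varsigma\sqrt WG_1(\sigma+iU)^{-1}g$, which gives the bound $K$ in $L^2$. The identity $\omega=(g-iU''G_1\omega)/(\sigma+iU)$ upgrades this to $H^{20}$, proving (ii).

For (iii), split $f=f_++f_-$ according to the sign of $\varsigma$. Since $ikG_k$ is skew-adjoint, only the cross terms survive. By Cauchy-Schwarz,
$$ |\Re\langle ikG_kf,\varsigma f\rangle|\leq\|f\|_*^2\Big(\iint k^2G_k(Z,Z')^2\,W_*(Z)W_*(Z')\Big)^{1/2}, $$
the integral being over $\varsigma(Z)=1$, $\varsigma(Z')=-1$. The terms containing $\eps^4$ or $W_3$ contribute $O(\theta\eps)$ to the square root. On $I_1\times I_2$ we have, uniformly in $k$,
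$$ |kG_k|\leq\eps\Big(\frac{|k|}{2\cosh(k\pi/2)}+O(\theta)\Big)\leq\eps\Big(\frac1{\sqrt2\pi}+O(\theta)\Big), $$
because $\cosh x\geq\sqrt2|x|$. As $2\cosh(\pi/2)/(\sqrt2\pi)<1.13$, the first inequality follows. For the second, use $U''/W_*=\varsigma(1-\eps^4/W_*)$. By \eqref{green}, the term with $\eps^4$ contributes $O(\eps^2)\|f\|_*^2$.
\end{proof}

Next we compute the nonlinear corrections to the unstable mode. Let $\Psi_0(Z):=\int_0^ZU$.

\begin{lemma}[Higher harmonics]\label{harm}
There are real functions $\omega_j(x,Z)$, $1\leq j\leq M$, which are trigonometric polynomials in $x$ and are supported in the layers, with $\omega_1=\Re(e^{ix}\hat\omega)$ and the following properties. With $\Psi_j:=-G\omega_j$ and any fixed $n,n'\geq0$,
\begin{equation}\label{harm-bd}
|\partial_x^n(\eps\partial_Z)^{n'}\omega_j|\leq\ell\eps^{1-j}W_*,\qquad|\partial_x^n\Psi_j|+|\partial_x^n\partial_Z\Psi_j|\leq\ell\eps^{1-j}.
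\end{equation}
Near $Z_c$ all derivatives of $\Psi_j$ are at most $\ell\eps^{1-j}$. If $0\leq B\leq\eps^2\ell$, then
$$ (\omega,\Psi)=(U',\Psi_0)+\sum_{j=1}^M(Be^{\gamma s})^j(\omega_j,\Psi_j)(X-cs,Z) $$
satisfies $\|\partial_s\omega+\{\Psi,\omega\}\|_{C^1}\leq\rho e^{2\gamma s}$ for $s\leq0$.
\end{lemma}

\begin{proof}
Let $d:=\eps$ on $I_1\cup I_3$ and $d:=1$ on $I_2$. Say that a smooth function supported in the layers has \emph{size $P$} if $|(d\partial_Z)^nf|\leq\ell PW_*$ for every fixed $n$. The bound $|b^{(n)}|\lesssim b(1+|\log b|)^{C_n}$ shows that $U''$ has size $1$.

If $f$ has size $P$, then \eqref{green} and the equation for $G_kf$ show that $d^{-1}G_kf$ and $\partial_ZG_kf$, with all their $d\partial_Z$ derivatives, are at most $\ell P$ on the layers. So if $f$ and $g$ are trigonometric polynomials with coefficients of sizes $P$ and $P'$, then $\{Gf,g\}$ has coefficients of size $PP'$.

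For $j\geq2$, the $k$-th Fourier coefficient $f$ of $\omega_j$ is required to solve
$$ (j\gamma-ikc-L_k)f=g, $$
where $g$ is the $k$-th coefficient of $-\sum_{j'+j''=j}\{\Psi_{j'},\omega_{j''}\}$. By induction $g$ has size $\eps^{2-j}$. Proposition \ref{spec}(iii) gives a solution with $\|f\|_*\leq\ell\eps^{1-j}$, and
$$ f=\frac{g-ikU''G_kf}{j\gamma+ik(U-c)}. $$
The reciprocal of the denominator, with its $d\partial_Z$ derivatives, is $O(1/\eps)$. For $k\neq0$ it is $O(1)$ on $I_2\cup I_3$, where $|U-c|\gtrsim1$. On $I_1$ the factor $G_kf$ is $O(\eps\|f\|_*)$. Induction on the number of derivatives now shows that $f$ has size $\eps^{1-j}$. The same formula with $g=0$ treats $j=1$.

This proves \eqref{harm-bd}, and the bounds near $Z_c$ hold because $\Psi_j$ is harmonic there. The terms left over in the Euler equation have degree greater than $M$ in $Be^{\gamma s}$, and hence size $\eps^{M+3}e^{2\gamma s}$. This gives the last claim.
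\end{proof}

\section{Proof of Theorem \ref{main}}

We will prove the following statement.

\begin{proposition}\label{visc}
For large $m$ there is a smooth mean zero solution $v$ of \eqref{ns} on $[0,T_*]$, with viscosity $\nu=\rho m^{-2}$, such that
$$ \|v(0)\|_{H^1}\leq\rho^{-21},\qquad|v|\leq3,\qquad\|\nabla v(T_*)\|_{L^2}^2\geq\rho^{56}m^{5/2}. $$
\end{proposition}

Granting this, $u(t,x):=\nu^{-1}v(t/\nu,x)$ solves \eqref{ns} with unit viscosity up to the time $T=\nu T_*\leq1$. Its initial $H^1$ norm and its speed are at most $m^{2+22M\delta}$, while $\|u(T)\|_{H^1}\geq m^{13/4-27M\delta}$. Given $\eta$, we take $\delta$ small; given $A$, we take the largest $m$ with $m^{2+22M\delta}\leq A$. Theorem \ref{main} follows.

For the proof of the proposition we fix
\begin{equation}\label{par}
\Lambda:=\rho^{13}m^{1/2},\qquad B:=\frac{\gamma^2\log^2\Lambda}{4S}\leq\eps^2\ell,
\end{equation}
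and the envelopes $\chi_0:=\chi(y/\rho)$ and $\chi_1:=\chi(2y/\rho)$. Note that $\chi_0=1$ on the support of $\chi_1$.

\subsection{The primary wave}\label{primary}

Errors in \eqref{fast} can be amplified by $e^{\gamma|s_*|}$, so we need exponentially accurate approximations. For functions of $(y,Z)$, put
$$ \|f\|_\varrho:=\sum_{n,n'\geq0}\frac{\varrho^{n+n'}}{(n+n')!^{1+\delta}}\|(\rho\partial_y)^n(\eps\partial_Z)^{n'}f\|_{L^\infty}. $$
This is an algebra norm. For a triple $f=(\omega,\Psi,\vartheta)$ we use the sum of the norms of $\omega$, $\Psi_{ZZ}$, $\vartheta$ and $\vartheta_Z$; it also controls $\Psi$ and $\Psi_Z$, since $\Psi$ is odd.

Choose $\varrho_0\gtrsim1$ so small that $U$, $U'$, $\chi_0$, $\chi_1$, $\Gamma_0$, $R^{\pm1}$ and $(R-1)/\rho$ have bounded norms for $\varrho=2\varrho_0$. Choose radii $\varrho_j\downarrow\varrho_0/2$ with gaps comparable to $(j+1)^{-1-\delta}$, and write $\|\cdot\|_j:=\|\cdot\|_{\varrho_j}$. Comparing the series term by term gives
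\begin{equation}\label{cauchy}
\|\partial_yf\|_{j+1}+\|\partial_Zf\|_{j+1}\lesssim\rho^{-1}(j+1)^{1+3\delta}\|f\|_j.
\end{equation}
The same holds for two derivatives, with the factor squared.

We claim that there is a smooth triple $f^\I=(\omega^\I,\Psi^\I,\vartheta^\I)$, supported in $|y|\leq2\rho$, which solves \eqref{fast} up to errors $O(e^{-2N})$ in $L^\infty$, and which satisfies at all times
\begin{equation}\label{prim}
\|f^\I-\chi_0\,(U',\Psi_0,U/\sqrt3)\|_{\varrho_0/2}\leq K\rho.
\end{equation}

In the variables $(t,y,Z)$ the system \eqref{fast} has the form
\begin{equation}\label{slow}
\begin{split}
\partial_t\omega+\omega-2\Gamma_0R^{-2}\vartheta_Z-\rho\omega_{ZZ}&=\mathcal N_1\\
\partial_t\vartheta+\vartheta+\Gamma_0'\Psi_Z-\rho\vartheta_{ZZ}&=\mathcal N_2\\
\Psi_{ZZ}-R\omega&=\mathcal N_3,
\end{split}
\end{equation}
with $\mathcal N(f)=\alpha Q(f,f)+m^{-2}Df+(0,\nu\alpha^{-1}R\Gamma_0'',0)$. Here $D$ is a differential operator of order two in $y$, and the last term has norm $O(1/m)$. The quadratic term is
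$$ Q(f,f)=\big(\Psi_y\omega_Z-\Psi_Z\omega_y+R^{-2}\partial_Z\vartheta^2,\ \Psi_y\vartheta_Z-\Psi_Z\vartheta_y,\ 0\big). $$
We measure $\mathcal N$ by the norms of $\mathcal N_1$, $\mathcal N_2$, $\partial_Z\mathcal N_2$ and $\mathcal N_3$. Then $Q$ costs at most one derivative on each factor.

All our triples and sources will be supported in $|y|\leq2\rho$, with their $Z$-dependent parts supported in $|y|\leq\rho$. Both $\mathcal N$ and the linear evolution preserve this property. For $|y|\leq\rho$ and $\mathcal N=0$, the pair $(R\omega,\,2\Gamma_0R^{-1}\vartheta_Z)$ evolves under
$$ \begin{pmatrix}-1&1\\1&-1\end{pmatrix}+\rho\partial_Z^2, $$
which generates a bounded semigroup. The $Z$-mean of $\vartheta$ decays. So the solution of \eqref{slow} with prescribed $\mathcal N$ and zero data obeys
\begin{equation}\label{duh}
\|f(t)\|_j\lesssim\|\mathcal N_3(t)\|_j+\int_0^t\|\mathcal N(t')\|_j\,dt'.
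\end{equation}

Let $f_0$ be the solution for $\mathcal N=0$ in which both members of the pair equal $\chi_0e^{\rho t\partial_Z^2}U'$ and $\vartheta$ has mean zero. Since $R=1+O(\rho)$, $2\Gamma_0(0)=\sqrt3$ and $T_*\leq\log m$, it satisfies \eqref{prim} with radius $\varrho_0$. Let $f_{j+1}$ solve \eqref{slow} with source $\mathcal N(f_j)$ and with the same initial $(\omega,\vartheta)$ as $f_0$. We show by induction that
$$ \|f_j(t)-f_{j-1}(t)\|_j\leq\Theta(t)^j\quad(1\leq j\leq N),\qquad\Theta:=\rho^{10}(1+\alpha/a). $$
The case $j=1$ follows from \eqref{duh} and $\int\alpha\,dt\leq a$. Suppose the bound holds up to $j$. Applying \eqref{cauchy} to each increment separately, we see that the first derivatives of $f_j$ and $f_{j-1}$ are $O(1/\rho)$ in $\|\cdot\|_{j+1}$. Therefore
$$ \|f_{j+1}-f_j\|_{j+1}\lesssim\rho^{-2}(j+1)^{1+3\delta}\int_0^t\alpha\Theta^j\,dt'+m^{-2}\rho^{-2}N^{2+6\delta}T_*\Theta^j. $$
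Now $\alpha=\rho^{10}\Theta'$, so the integral is at most $\rho^{10}\Theta^{j+1}/(j+1)$. Since $N^\delta\leq1/\eps$ and $N\leq2am$, the right side is at most $K\rho^8\Theta^{j+1}$. This closes the induction.

We take $f^\I:=f_N$. Its error is $\mathcal N(f_N)-\mathcal N(f_{N-1})$, which is at most $m^{O(1)}(2\rho^{10})^N\leq e^{-2N}$. This proves the claim.

\subsection{The secondary wave}

We claim that there is a triple $f^\II=(\omega^\II,\Psi^\II,\vartheta^\II)$, smooth in $(X,Z)$ and supported in $|y|\leq\rho/2$, which solves the linearisation of \eqref{fast} at $f^\I$ up to errors $O(e^{-2N})$ in $L^\infty$, and such that, in $C^{15}_{X,Z}$,
\begin{equation}\label{sec}
\begin{split}
(\omega^\II,\Psi^\II)&=B\chi_1e^{\gamma s}(\omega_1,\Psi_1)(X-cs,Z)+O(K\rho e^{\mu s}),\\
\vartheta^\II&=O(Ke^{\mu s}).
\end{split}
\end{equation}
The point is that the wave reaches the amplitude $B\chi_1$ at the same time $s=0$ for all $y$. To achieve this we solve for its unstable component backwards in time.

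We look for $f^\II=\Re(e^{iX}g)$ with $g=(\omega,\Psi,\vartheta)(s,y,Z)$, so that $\partial_X$ acts on $g$ as $i+m^{-1}\partial_y$. The linearised operator is $\mathcal L-\mathcal P$, where
$$ \mathcal Lg:=\begin{pmatrix}(\partial_s+iU-\rho h\partial_Z^2)\omega-iU''\Psi\\(\partial_s+iU-\rho h\partial_Z^2)\vartheta-iU'\Psi/\sqrt3\\\omega-\Psi_{ZZ}+\Psi\end{pmatrix} $$
does not involve $y$. We extend $h$ to $s\in\R$ by constants, and set $\mathcal P=0$ outside $[s_*,0]$.

Let $\mathcal H:=L^2(\R,e^{-2\mu s}ds;H^{20}_Z)$, and let $\mathcal H^\infty$ have the norm $\sup_se^{-\mu s}\|\cdot\|_{H^{20}}$. Let $\mathcal X$ be the space of triples with
$$ \omega,\vartheta,\Psi_{ZZ}\in\mathcal H\cap\mathcal H^\infty,\qquad(\rho h)^{1/2}\omega_Z,\ (\rho h)^{1/2}\vartheta_Z\in\mathcal H. $$
Let $\mathcal Y:=\mathcal H\times\mathcal H\times(\mathcal H\cap\mathcal H^\infty)$. The usual parities are understood.

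We first construct a right inverse $\mathcal R:\mathcal Y\to\mathcal X$ of $\mathcal L$ with norm at most $K$. Let $\mathcal T_h$ be the forward solution operator of $\partial_s+iU-\rho h\partial_Z^2$, and $\mathcal T_0$ that of $\partial_s+iU$. Since $\mu\gtrsim\eps$, energy estimates bound $\mathcal T_h$ by $K$ from $\mathcal H$ into the norm that $\mathcal X$ places on $\omega$. Put $V:=-iU''G_1$. For a source $(F_1,F_2,F_3)$ we must take $\Psi=G_1(F_3-\omega)$ and solve
$$ (1-\mathcal T_hV)\omega=\mathcal T_h(F_1-VF_3). $$
By Proposition \ref{spec}(ii) and Plancherel's theorem in $s$, the operator $\partial_s-L_1$ has an inverse of norm at most $K$ on $\mathcal H$. Hence so does $1-\mathcal T_0V$, whose inverse is $1+(\partial_s-L_1)^{-1}V$. As $V$ gains two derivatives,
$$ (\mathcal T_h-\mathcal T_0)V=\mathcal T_h\,\rho h\partial_Z^2\,\mathcal T_0V $$
has norm at most $K\rho$. So $1-\mathcal T_hV$ is invertible, with inverse bounded by $K$. The equation for $\omega$ then gives its remaining bounds, and we obtain $\vartheta$ by applying $\mathcal T_h$. The same equation shows that $\mathcal R$ preserves smoothness in $Z$.

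For functions of $y$ supported in $|y|\leq\rho/2$, with values in $\mathcal X$ or $\mathcal Y$, we use the norms
$$ \sum_{n\geq0}\frac{(\varrho_j/10)^n}{n!^{1+\delta}}\sup_y\|(\rho\partial_y)^ng\|, $$
and call the resulting spaces $\mathcal X_j$, $\mathcal Y_j$. Then $\mathcal R:\mathcal Y_j\to\mathcal X_j$ still has norm at most $K$. By \eqref{prim}, the terms of $\mathcal P$ are of three kinds, with coefficient bounds that hold in the corresponding Gevrey norms.
\begin{itemize}
\item[(a)] One of $\omega,\vartheta,\Psi,\Psi_Z,\Psi_{ZZ}$, multiplied by $O(K\rho)$.
\item[(b)] One or two derivatives $m^{-1}\partial_y$ of $\omega$, $\vartheta$ or $\Psi$, multiplied by $O(K)$. For $j\leq N$, each such derivative costs $N^{1+3\delta}/(\rho m)\leq K\rho^{19}$, as in \eqref{cauchy}.
\item[(c)] The terms $\Psi^\I_X\omega_Z$, $\Psi^\I_X\vartheta_Z$ and $O(h)\vartheta_Z$. Their coefficients are $O(K/\rho m)$ or $O(h)$, hence $O(\rho(\rho h)^{1/2})$.
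\end{itemize}
Terms of the third kind do not occur in the elliptic equation. Thus $\mathcal P:\mathcal X_j\to\mathcal Y_{j+1}$ has norm at most $K\rho$ for $j\leq N$.

Now let
$$ g_0:=B\chi_1e^{\lambda s}\Big(\hat\omega,\ \hat\psi,\ \frac{iU'\hat\psi}{\sqrt3(\lambda+iU)}\Big). $$
This is annihilated by $\mathcal L$ apart from the viscous terms. Since $\gamma>\mu$, the error $E_0:=1_{[s_*,0]}(\mathcal L-\mathcal P)g_0$ has norm at most $K\rho$ in $\mathcal Y_1$. Put
$$ g:=g_0-\sum_{j=0}^{N-1}(\mathcal R\mathcal P)^j\mathcal RE_0. $$
The sum has norm at most $K\rho$ in $\mathcal X_N$, which gives \eqref{sec}. On $[s_*,0]$ we have $(\mathcal L-\mathcal P)g=(\mathcal P\mathcal R)^NE_0$. By the $\mathcal H^\infty$ bounds this is pointwise at most $m^{O(1)}(K\rho)^N\leq e^{-2N}$. The claim is proved.

\subsection{Stability}

Evaluating $\omega_j,\Psi_j$ at $(X-cs,Z)$, we define
\begin{align*}
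(\omega^\app,\Psi^\app)&:=(\omega^\I,\Psi^\I)+(\omega^\II,\Psi^\II)+\sum_{j=2}^M(B\chi_1e^{\gamma s})^j(\omega_j,\Psi_j),\\
\vartheta^\app&:=\vartheta^\I+\vartheta^\II,\\
(\omega^w,\Psi^w)&:=\sum_{j=1}^M(B\chi_1e^{\gamma s})^j(\omega_j,\Psi_j),\\
(\bar\omega,\bar\Psi)&:=\chi_0(U',\Psi_0)+(\omega^w,\Psi^w).
\end{align*}
By \eqref{prim} and \eqref{sec},
\begin{equation}\label{model}
\|\omega^\app-\bar\omega\|_{C^3}+\|\Psi^\app-\bar\Psi\|_{C^3}\leq K\rho.
\end{equation}
The errors $r_1,r_2,r_3$ of the approximate solution in the three equations of \eqref{fast} are supported in $|y|\leq2\rho$, and obey
\begin{equation}\label{res}
|r_1|+|r_3|\leq K\rho e^{2\mu s},\qquad|r_2|\leq Ke^{2\mu s}.
\end{equation}
To see this, expand around $f^\I$. The errors of $f^\I$ and $f^\II$ are $O(e^{-2N})\leq\rho e^{2\mu s}$. Every other term is either quadratic in the perturbation or linear in the harmonics $j\geq2$, and so is $O(Ke^{2\mu s})$. In the first and third equations we may replace $f^\I$ and $f^\II$ in these terms by their leading parts, set $R=1$, and discard the terms containing $h$ or a derivative of $\chi_1$. The cost is $O(K\rho e^{2\mu s})$. What remains is controlled by Lemma \ref{harm}, with $B\chi_1$ in place of $B$.

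Let $(\omega,\Psi,\vartheta)$ be the exact solution of \eqref{fast} with $(\omega,\vartheta)=(\omega^\app,\vartheta^\app)$ at $s=s_*$. Write $\tilde\omega:=\omega-\omega^\app$, and similarly $\tilde\Psi,\tilde\vartheta$. Let $q$ be an even integer comparable to $\log m$. We claim that on $[s_*,0]$,
\begin{equation}\label{stab}
\|\nabla\tilde\Psi\|_{L^\infty}+\|\nabla^2\tilde\Psi\|_{L^q}\leq K\rho^{1/4}e^{2\mu s},\qquad\|\tilde\vartheta\|_{L^\infty}\leq Ke^{2\mu s},
\end{equation}
where all norms and derivatives are in $(X,Z)$.

With $D_s:=\partial_s+\{\Psi,\cdot\}$ and $\Gamma^\app:=\Gamma_0+\alpha\vartheta^\app$, the equations for the differences are
\begin{align*}
D_s\tilde\omega+\{\tilde\Psi,\omega^\app\}&=h\big[-\tilde\omega+R^{-2}\partial_Z((\Gamma+\Gamma^\app)\tilde\vartheta)\\
&\qquad\qquad+\rho(\tilde\omega_{ZZ}+R\tilde\omega_{XX}+2R_X\tilde\omega_X)\big]-r_1\\
D_s\tilde\vartheta+\{\tilde\Psi,\vartheta^\app\}&=h\big[-\tilde\vartheta-\Gamma_0'\tilde\Psi_Z+\rho(\tilde\vartheta_{ZZ}+R\tilde\vartheta_{XX})\big]-r_2\\
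R^{-1}\tilde\Psi_{ZZ}+\tilde\Psi_{XX}&=\tilde\omega+r_3.
\end{align*}
The maximum principle gives $|\Gamma|\leq1$. We use a continuity argument, with the hypothesis
\begin{equation}\label{boot}
\|\nabla\tilde\Psi\|_{L^\infty}\leq\rho^{1/4}e^{2\mu s}.
\end{equation}
It holds initially by \eqref{res}.

\emph{Step 1: bounds in $L^q$.} The approximate solution, $\Gamma_0$ and the $r_j$ are supported in a set of area $O(m)$, and $m^{1/q}\lesssim1$. So the second equation gives $\|\tilde\vartheta\|_{L^q}+\|\tilde\vartheta\|_{L^\infty}\leq Ke^{2\mu s}$. Multiply the first equation by $\tilde\omega^{q-1}$, integrate the term containing $\tilde\vartheta$ by parts, and use the dissipation to absorb $\tilde\omega_Z$. This yields
$$ \partial_s\|\tilde\omega\|_{L^q}^2\leq K\rho^{1/4}e^{2\mu s}\|\tilde\omega\|_{L^q}+O(qh/\rho)\|\tilde\vartheta\|_{L^q}^2. $$
Since $h\leq\rho^{20}$, we get
\begin{equation}\label{lq}
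\|\tilde\omega\|_{L^q}\leq K\rho^{1/4}e^{2\mu s}.
\end{equation}
The operator $\nabla^2G$ has norm $O(q)$ on $L^q$, and $q|R-1|\ll1$. Hence \eqref{stab} follows from \eqref{boot}.

\emph{Step 2: a sharp local bound in $L^2$.} Define the weights
$$ \W:=W_*+\varsigma\,\partial_Z\omega^w,\qquad\varphi:=\exp\big(-\rho^{1/2}\sqrt{1+(X-X_0)^2}\big), $$
where $X_0\in\R$ is arbitrary. By \eqref{harm-bd}, $\W=(1+O(\eps\ell))W_*$, and $\|\W\|_{C^1}\leq K$. The definition is arranged so that
\begin{equation}\label{grad}
\bar\omega_Z=\chi_0\,\varsigma\,(\W-\eps^4),\qquad|\bar\omega_X|\leq\eps^2\ell\chi_0\W+K\rho.
\end{equation}
Moreover
\begin{equation}\label{dw}
|D_s\W|\leq\eps^2\ell\,\W.
\end{equation}
Indeed, by \eqref{model} and \eqref{boot} we may replace $\Psi$ by $\bar\Psi$ in $D_s$, at the cost of $K\rho^{1/4}\ll\eps^6$. Off the support of $\chi_1$ we have $\W=W_*(Z)$ and $\bar\Psi_X=O(\rho)$. On the support we have $\W=\varsigma\bar\omega_Z+\eps^4$. Differentiating the Euler equation of Lemma \ref{harm} gives there
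$$ \partial_s\bar\omega_Z+\{\bar\Psi,\bar\omega_Z\}=-\bar\Psi_{ZZ}\bar\omega_X+\bar\Psi_{XZ}\bar\omega_Z+O(K\rho). $$
As $\bar\Psi_{ZZ}=O(1)$ and $|\bar\Psi_{XZ}|\leq\eps^2\ell$, we obtain \eqref{dw}.

Consider the energy
$$ E:=\int_\R\int_0^\pi\varphi^2\Big(\frac{\tilde\omega^2}{\W}+\rho^2\tilde\vartheta^2\Big)\,dZ\,dX. $$
Call a term \emph{acceptable} if it is at most $\eps^2\ell E+K\rho^{3/4}e^{2\mu s}E^{1/2}$. Since $\|\varphi\|_{L^2}\lesssim\rho^{-1/4}$, elliptic estimates and \eqref{res} give
\begin{equation}\label{ell}
\sum_{j\leq2}\|\varphi\nabla^j\tilde\Psi\|_{L^2}\leq KE^{1/2}+K\rho^{3/4}e^{2\mu s}.
\end{equation}
We go through the terms of $\frac12\partial_sE$.

The transport terms are acceptable by \eqref{dw} and $|\varphi_X|\leq\rho^{1/2}\varphi$. The terms with $r_1,r_2$ are acceptable by \eqref{res}. The viscous terms give a nonpositive dissipation plus $O(K\rho E)$. After an integration by parts, the term with $\partial_Z((\Gamma+\Gamma^\app)\tilde\vartheta)$ is bounded by half of that dissipation plus $Kh\rho^{-3}E$. The terms containing $\tilde\Psi$ in the equation for $\tilde\vartheta$ are acceptable by \eqref{ell} and the factor $\rho^2$ in $E$. By \eqref{model} we may also replace $\omega^\app$ by $\bar\omega$. There remains
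\begin{equation}\label{mainterm}
\iint\varphi^2\,\frac{\tilde\omega}{\W}\,(\tilde\Psi_X\bar\omega_Z-\tilde\Psi_Z\bar\omega_X).
\end{equation}

Put $f:=\varphi\chi_0^{1/2}\tilde\omega$, so that $\|f\|_*^2\leq(1+\eps\ell)E$, the norm now being taken in both variables. Apply the Laplacian to $\varphi\chi_0^{1/2}\tilde\Psi$, and use \eqref{ell} and $R=1+O(\rho)$. We find
$$ \|\varphi\chi_0^{1/2}\nabla\tilde\Psi+\nabla Gf\|_{L^2}\leq K\rho^{1/2}E^{1/2}+K\rho^{3/4}e^{2\mu s}. $$
So by \eqref{grad}, up to acceptable terms, \eqref{mainterm} is at most
$$ \Big|\iint\varsigma f\,\partial_XGf\Big|+\iint\frac{\eps^4}{\W}|f||\partial_XGf|+\eps^2\ell\iint|f||\partial_ZGf|. $$
By Plancherel's theorem in $X$ and \eqref{green}, the last two terms are acceptable. By Proposition \ref{spec}(iii), the first is at most $1.15\gamma\|f\|_*^2$. We conclude that
$$ \tfrac12\partial_sE\leq1.2\gamma E+K\rho^{3/4}e^{2\mu s}E^{1/2}. $$
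Since $E(s_*)=0$ and $2\mu=1.8\gamma$, this gives $E^{1/2}\leq K\rho^{3/4}e^{2\mu s}$.

\emph{Step 3: closing the argument.} As $X_0$ was arbitrary, $\tilde\omega$ has $L^2$ norm at most $K\rho^{3/4}e^{2\mu s}$ on every cell $[X_0,X_0+1]\times[0,\pi]$. Interpolating with the $L^6$ bound implied by \eqref{lq}, its $L^3$ norm on every cell is at most $K\rho^{1/2}e^{2\mu s}$. The kernel of $G$ decays exponentially, and $R=1+O(\rho)$. So elliptic regularity gives $\|\nabla\tilde\Psi\|_{L^\infty}\leq K\rho^{1/2}e^{2\mu s}$. This improves \eqref{boot}, and \eqref{stab} is proved.

\subsection{Compression of the swirl}

We now show that
\begin{equation}\label{big}
\int_{|y|\leq\rho}\int_0^{2\pi}|\partial_z\Gamma(T_*,y,z)|^2\,dz\,dy\geq\rho^{55}m^{5/2}.
\end{equation}
Fix $X_0\in2\pi\Z$ with $|X_0|\leq\rho m/5$. We use the backward time $\tau:=-\gamma s$, for $0\leq\tau\leq\tau_1:=2\log(1/\rho)$, and the coordinates
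$$ \xi=(\xi_1,\xi_2):=\big(X-X_0-cs,\ S(Z-Z_c)/\gamma\big). $$
We stay in the box $|\xi|\leq\eps^{1/3}$. There $\chi_1=1$ and $U=c-\gamma\xi_2$, and $\alpha$ is comparable to $a$.

Since $\hat\psi(Z_c)=-1$, the leading part of $\Psi_X$ is $Be^{-\tau}\sin\xi_1$. By Lemma \ref{harm}, \eqref{par}, \eqref{model} and \eqref{stab}, backward trajectories of the velocity $(\Psi_Z,-\Psi_X)$ obey
\begin{equation}\label{ode}
\frac{d\xi}{d\tau}=\begin{pmatrix}0&1\\\kappa^2&0\end{pmatrix}\xi+e(\tau,\xi),\qquad\kappa(\tau):=\tfrac12e^{-\tau/2}\log\Lambda,
\end{equation}
where in the box
\begin{equation}\label{err}
|e|\leq\eps\ell,\qquad|e(\tau,\xi)-e(\tau,\xi')|\leq\eps^{1/2}(|\xi-\xi'|+m^{-1}).
\end{equation}
In more detail, the term $\kappa^2(\sin\xi_1-\xi_1)$ is at most $\eps\ell$, with gradient at most $\eps^{2/3}\ell$. The other contributions of $\Psi^\app$ are at most $\eps\ell$ in $C^1$. For $\tilde\Psi$ we use Morrey's inequality, which gives $\nabla\tilde\Psi$ the modulus of continuity $K\rho^{1/4}w^{1-2/q}\leq K\rho^{1/4}(w+m^{-1})$.

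Let $\Phi(\tau,\tau')$ be the propagator of the linear part of \eqref{ode}, and put $\mathcal G(\tau):=\exp\int_0^\tau\kappa\leq\Lambda$. The entries of $\Phi$ are nonnegative for $\tau\geq\tau'$. For nonnegative solutions, since $\kappa$ decreases,
$$ (\kappa\xi_1+\xi_2)'\leq\kappa(\kappa\xi_1+\xi_2),\qquad(\xi_1+\xi_2/\kappa)'\geq\kappa(\xi_1+\xi_2/\kappa). $$
The first inequality bounds $\xi_2$, and hence $\xi_1$ by integration. We apply the second up to the time when $\kappa=1$, at which $\mathcal G=e^{-2}\Lambda$, and then let one more unit of time pass. This gives
\begin{equation}\label{prop}
\|\Phi(\tau,\tau')\|\leq\ell\,\mathcal G(\tau)/\mathcal G(\tau'),\qquad\Phi_{22}(\tau_1,0)\geq\Lambda/\ell.
\end{equation}

Next we find a trajectory that stays near the saddle. For a prescribed function $e(\tau)$, consider \eqref{ode} with the boundary conditions $\xi_1(0)=x_0$, $\xi_2(\tau_1)=0$. Its solution obeys $\sup|\xi|\leq\ell(|x_0|+\sup|e|)$. Indeed, subtracting $x_0$ from $\xi_1$ reduces this to $x_0=0$. Integrating $(\xi_1\xi_2)'$ then gives
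$$ \int\xi_2^2\leq\sup|e|\int(|\xi_1|+|\xi_2|), $$
while $\sup|\xi_1|\leq\int(|\xi_2|+|e|)$ and $\sup|\xi_2|\leq\int(\kappa^2|\xi_1|+|e|)$. By \eqref{err} and Schauder's theorem, for every $|x_0|\leq\eps^{1/2}$ the nonlinear equation \eqref{ode} has a solution $\xi^*$ with these boundary values and with $|\xi^*|\leq\eps^{1/2}\ell$.

We compare the values of $\Gamma$ at $\tau=0$ at the two points
$$ P_\iota:=\xi^*(0)+(0,\iota\eps^{1/2}/\Lambda),\qquad\iota=0,1. $$
The swirl solves $D_s\Gamma=\rho h(\Gamma_{ZZ}+R\Gamma_{XX})$. By the Feynman-Kac formula, its value at $P_\iota$ is the expected value of $\Gamma$ at time $\tau_1$ at the point $\xi^\iota(\tau_1)$. Here $\xi^\iota$ starts at $P_\iota$ and solves \eqref{ode} with a continuous martingale $\mathsf n$ added. The quadratic variation of $\mathsf n$ is at most $K\rho/(am)$. So, outside an event of probability $1/m$,
$$ \sup|\mathsf n|\leq\rho^{-11}m^{-1/2}=\rho^2/\Lambda. $$
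In that case $w:=\xi^\iota-\xi^*-\mathsf n$ solves the linear part of \eqref{ode} with an error $O(\eps^{1/2}|w|+\ell\rho^2/\Lambda)$, for as long as $\xi^\iota$ is in the box. Duhamel's formula and \eqref{prop} give first $|w|\leq\eps^{1/2}\ell\,\mathcal G/\Lambda$, so that $\xi^\iota$ never leaves the box. They then give
$$ |w(\tau)-\Phi(\tau,0)w(0)|\leq\eps\ell. $$
Consequently $|\xi^0_2(\tau_1)|\leq\eps\ell$, whereas $\xi^1_2(\tau_1)\geq\eps^{1/2}/\ell$.

At time $\tau_1$ we have $e^{\mu s}\leq\rho$. So by \eqref{prim}, \eqref{sec} and \eqref{stab}, in the box,
$$ \Gamma=\text{const}-\frac{\alpha\gamma}{\sqrt3}\,\xi_2+O(K\rho a+1/m). $$
Since $|\Gamma|\leq1$, the exceptional events contribute $O(1/m)$. Hence the values of $\Gamma$ at $P_0$ and $P_1$ differ by at least $a\eps^2$. These points have the same $X$ coordinate, and their $Z$ coordinates differ by less than $1/\Lambda$. By Cauchy-Schwarz,
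$$ \int_0^\pi|\Gamma_Z|^2\,dZ\geq a^2\eps^4\Lambda\qquad\text{for }s=0,\ |X-X_0|\leq\eps^{1/2}. $$
As $X_0$ varies, this covers a set of $y$ of measure $\gtrsim\rho\eps^{1/2}$. Since $\partial_z=m\partial_Z$, the left side of \eqref{big} is $\gtrsim\eps^{9/2}\rho^{54}m^{5/2}$. This proves \eqref{big}.

\subsection{Return to the torus}

Let $(\zeta,\psi,\Gamma)$ be the solution of \eqref{axi} just constructed. By \eqref{model} and \eqref{stab}, $|\nabla\psi|\leq K\alpha$. The velocity is thus bounded, the data are of size $m^{O(1)}$ in $H^{12}$, and $\nu\geq m^{-3}$. Parabolic regularity, applied on time intervals of length $m^{-O(1)}$, bounds $\zeta$ and $\Gamma$ by $m^{O(1)}$ in $H^{10}$.

We first check that the solution is negligible away from $|y|\leq2\rho$. Let
$$ g(y):=\tfrac m2\min\big(\rho,(|y|-2\rho)_+\big). $$
Since $|g'|\leq m/2$ and $\nu m^2\leq1$, weighted energy estimates give
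\begin{align*}
\partial_t\|e^g\Gamma\|_{L^2}^2&\lesssim(Km\alpha+1)\|e^g\Gamma\|_{L^2}^2,\\
\partial_t\|e^g\zeta\|_{L^2}^2&\lesssim(Km\alpha+1)\|e^g\zeta\|_{L^2}^2+\nu^{-1}\|e^g\Gamma\|_{L^2}^2.
\end{align*}
Initially $g=0$ on the supports, so both norms stay below $m^{O(1)}e^{Kam}$. Since $\psi$ is odd with period $2\pi/m$, we have $m\|e^g\psi\|_{L^2}\leq\|e^g\psi_z\|_{L^2}$. Testing the elliptic equation against $e^{2g}\psi$ then gives $\|e^g\nabla\psi\|_{L^2}\lesssim\|e^g\zeta\|_{L^2}$.

Now $Ka\ll\rho$. Interpolating with the $H^{10}$ bounds, we see that $\zeta,\psi,\Gamma$ are $O(e^{-c_1\rho m})$ in $H^6$ on $|y|\geq7\rho/2$, for some absolute $c_1>0$. By \eqref{axi} and the same weighted elliptic estimate, $\partial_t\psi$ is similarly small in $H^2$ on $|y|\geq4\rho$.

Define $\bar v$ by \eqref{field}, after multiplying $\psi$ and $\Gamma$ by $\chi(y/8\rho)$. It is supported in a cylindrical shell on which $R=r^2$. So it is a smooth, divergence-free, mean zero field on $\T^3$. The expression
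$$ \mathcal F:=\partial_t\bar v+(\bar v\cdot\nabla)\bar v-\nu\Delta\bar v $$
has mean zero, and its curl comes only from the cutoff. Its Leray projection is therefore $O(e^{-c_2\rho m})$ in $L^2$, for some absolute $c_2>0$.

Split $\bar v=v^\I+v'$, where $v^\I$ is the field corresponding to $f^\I$, including the background $\Gamma_0$. By \eqref{prim}, \eqref{sec}, \eqref{harm-bd} and \eqref{stab},
$$ \|\nabla v^\I\|_{L^\infty}\lesssim Km\alpha+\rho^{-1},\qquad\|v'\|_{L^\infty}\leq K\alpha e^{\mu s}. $$
Let $v$ be the solution of \eqref{ns} on $\T^3$ with viscosity $\nu$ and $v(0)=\bar v(0)$. Put $w:=v-\bar v$; no symmetry is assumed of it. In the energy identity for $w$, we integrate the term containing $v'$ by parts and absorb $\nabla w$ in the dissipation. This gives
$$ \partial_t\|w\|_{L^2}\lesssim\big(\|\nabla v^\I\|_{L^\infty}+\nu^{-1}\|v'\|_{L^\infty}^2\big)\|w\|_{L^2}+e^{-c_2\rho m}. $$
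Since $\alpha\,dt=ds/m$, the time integral of the coefficient is at most
$$ Kam+O(T_*/\rho)+Kam/\rho\leq\rho^{18}m. $$
So $\|w\|_{L^2}\leq e^{-c_2\rho m/2}$ for as long as $v$ is smooth. While $|w|\leq1$, the solution $v$ is bounded, hence smooth and of size $m^{O(1)}$ in $H^5$. Interpolation then gives $\|w\|_{H^2}\leq1/m$. By continuity, $v$ exists on all of $[0,T_*]$ and satisfies this bound.

It remains to collect the estimates. We have $|\bar v|\leq2$, so $|v|\leq3$. At $t=0$ we have $m\alpha=\rho^{-20}$, so the curl of $v(0)$ is at most $K\rho^{-20}$ pointwise, and $\|v(0)\|_{H^1}\leq\rho^{-21}$. Finally, \eqref{big} and the bound on $w$ give $\|\nabla v(T_*)\|_{L^2}^2\geq\rho^{56}m^{5/2}$. This proves Proposition \ref{visc}, and with it Theorem \ref{main}.

\section{Remarks}

The energy identity forces the excess dissipation in Theorem \ref{main} to be brief. It builds up over a fraction $m^{-1+O(M\delta)}$ of a turnover time, so the theorem is consistent with Kolmogorov's law in its time-averaged form. What it rules out is any bound of that order which holds at each time, even for unforced flows with no concentration of velocity.

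Nor is there a conflict with the computations in \cite{kyp}, which cover a bounded range of initial enstrophies. Our parameters separate only for enormous $A$, and the data are delicate: the secondary wave starts exponentially small, with an envelope adjusted so that it matures everywhere at the same instant. We would not expect a gradient method to find such data.

We do not believe that $13/8$ is optimal. The swirl reaches the viscous scale only on sheets, which fill a fraction $m^{-1/2}$ of the volume. Heuristically, a secondary flow that mixed a substantial fraction of the volume chaotically would give $\|\nabla v\|_{L^2}^2\approx m^3$, and so the exponent $7/4$. Repeating the whole mechanism on the new, finer layers would suggest the exponents $2-2^{-n}$, which approach the upper bound of Proposition \ref{upper}. The obstacle is that viscosity destroys the seeds of the later stages before they are needed, so the flow would have to generate those seeds itself. We have proved neither improvement, and leave open whether $F_\flat(A)=A^{2-o(1)}$.

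\end{document}
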